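# The Lieb–Schultz–Mattis theorem in two dimensions without continuous symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lieb–Schultz–Mattis theorem on the two-dimensional torus for an arbitrary on-site symmetry, unitary or antiunitary. In particular, a translation-invariant system of half-odd-integer spins with time-reversal or $\mathbb Z_2\times\mathbb Z_2$ symmetry cannot have a unique gapped ground state on a large torus with comparable sides, one of them odd. For $U(1)$ symmetry we remove the arithmetic condition on the sides from Hastings's theorem, so even-by-even tori are covered. The only spectral hypothesis is the gap of the given Hamiltonian on the given torus.

## 1. Introduction

### Previous results

The Lieb–Schultz–Mattis (LSM) theorem [1, 2] forbids a unique gapped ground state in a translation-invariant, rotation-invariant chain of half-odd-integer spins. It has been extended in two directions.

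*Higher dimensions with continuous symmetry.* Following Oshikawa [3], Hastings [4] and Nachtergaele and Sims [5] proved the theorem in every dimension; see also [6]. These proofs insert a $U(1)$ flux continuously. They require the charge of a whole cross-section to be fractional, so they say nothing about spin $1/2$ on an even-by-even torus.

*Discrete symmetry in one dimension.* Following [7, 8], Ogata and Tasaki [9] proved the theorem for chains with only time-reversal or $\mathbb Z_2\times\mathbb Z_2$ symmetry. General symmetries and long-range chains are treated in [10, 11, 12]. These results cover cylinders of fixed circumference, but not tori whose sides grow together.

The theorem has long been expected for discrete symmetries in two dimensions [8, 13, 14]. The existing arguments use unproved assumptions, such as stability of the gap under a twist of the boundary condition. See [15] for a recent review.

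### Results

Let $\Lambda=\mathbb Z_{L_1}\times\mathbb Z_{L_2}$ with $L\le L_1,L_2\le\kappa L$ and the $\ell^\infty$ distance. Each site carries $\mathbb C^q$. Let $H=\sum_{x\in\Lambda}h_x$, where $h_x$ is Hermitian, has norm at most $1$, and is supported within distance $R\ge1$ of $x$. We call $H$ **$\gamma$-gapped** if its lowest eigenvalue $E_0$ is simple and all other eigenvalues are at least $E_0+\gamma$. Its ground state is then denoted by $\Omega$, with marginals $\rho_A$. The unit translations are $T_1,T_2$.

Let a group $G$ act on $\mathbb C^q$ by unitary or antiunitary operators with $u_gu_{g'}=\omega(g,g')u_{gg'}$. This defines $[\omega]\in H^2(G,U(1))$, where antiunitary elements act on $U(1)$ by conjugation.

**Theorem A.** *There is $L_0=L_0(q,R,\kappa,\gamma)$ with the following property. If $L\ge L_0$, and $H$ is $\gamma$-gapped and commutes with $T_1$ and all $u_g^{\otimes\Lambda}$, then $L_2[\omega]=0$.*

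For a half-odd-integer spin, both time reversal and the $\pi$ rotations about the three axes give a class of order two. This yields the two-dimensional form of both theorems of [9].

**Corollary.** *Fix a half-odd-integer spin, $R$ and $\kappa$. Suppose $L_2$ is odd, and $H$ is invariant under $T_1$ and under either time reversal or $\mathbb Z_2\times\mathbb Z_2$. Then the difference of the two lowest eigenvalues, counted with multiplicity, tends to zero as $L\to\infty$, uniformly in $H$.*

If $L_1$ is also odd, the degeneracy is elementary. The content is the case of even $L_1$, which is the geometry of [4, 5].

**Theorem B.** *Let $Q_x$ be the copies of a fixed on-site Hermitian operator with integer spectrum. Suppose $L\ge L_0(q,R,\kappa,\gamma,\|Q_x\|)$, and $H$ is $\gamma$-gapped and commutes with $T_1$, $T_2$ and $\sum_xQ_x$. Then the filling $\nu=\langle\Omega,Q_x\Omega\rangle$ is an integer.*

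The previously known conclusion was $\nu L_1,\nu L_2\in\mathbb Z$. Taking $Q_x=S^3_x+\frac12$, Theorem B excludes a unique gapped ground state for translation- and rotation-invariant half-odd-integer spins on **every** large $L\times L$ torus.

Both theorems rest on a split property. A *rectangle* is a product of two cyclic intervals, and may wrap around the torus.

**Theorem C.** *There are $c,\delta',L_0>0$, depending on $q,R,\kappa,\gamma$, with the following property. Let $H$ be $\gamma$-gapped, $L\ge L_0$ and $w\ge L^{1-\delta'}$. If $X$ is a rectangle and $F=\{x:\operatorname{dist}(x,X)>w\}$, then*
$$\|\rho_{XF}-\rho_X\otimes\rho_F\|_1\le e^{-cw}.$$

Ordinary exponential clustering does not give this, since it tests only product observables.

We obtain no rate for the closing of the gap. Finite groups on even-by-even tori, and dimensions three and higher, are not settled here.

### Method and credit

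We use Theorem C to insert one extra column into $\Omega$, in an essentially unique way. Uniqueness forces the new state to inherit the symmetries of $\Omega$. Comparing the two tori gives Theorems A and B.

The recent proof of the two-dimensional area law by OpenAI [16] contains estimates of the same kind as Theorem C, on planar domains and with inverse-polynomial errors. We therefore do not claim that phenomenon as new. We use no result of [16], but we borrow from its strategy:

- positive local terms, and the three-lines estimate in Lemma 2;
- Schur–Weyl observables and an auxiliary entangled pair;
- harmonic weights, randomly moving cuts, and repeated improvement of an entropy exponent.

Our implementation is different. It combines a tensor-network cost with complex interpolation, and its key step is Lemma 7. Spreading an entanglement cost over many cuts goes back to [17].

## 2. Preliminaries

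Throughout, $H$ is $\gamma$-gapped and $L$ is large. Constants $C,c>0$ depend only on the fixed parameters. We write $a\lesssim b$ for $a\le C(\log L)^Cb$. A quantity is *negligible* if it is $O(L^{-p})$ for every $p$, uniformly in $H$. We write $\approx$ for equality up to a negligible error, in trace norm for states.

Entropies $S(A)$ and mutual informations $I(A:B)$ refer to $\Omega$ unless indicated otherwise. Vectors are normalized before entropies are taken. By Fannes's inequality, negligible changes of a state change entropies negligibly.

For a bipartite operator put $\|T\|_\pi=\inf\sum_j\|A_j\|\|B_j\|$, over decompositions $T=\sum_jA_j\otimes B_j$. This norm is submultiplicative, and $\|T\|_\pi\le q^{2s}\|T\|$ if $T$ acts on $s$ sites.

We use the Lieb–Robinson bound [18] in the following form. Suppose a Hamiltonian has one term per site, of radius at most $r$ and norm at most $J$. For $|t|\le cw/(Jr^3)$, the evolution of an operator $O$ is within $L^Ce^{-cw/r}\|O\|$ of its evolution under the terms lying within distance $w$ of its support.

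**Lemma 1.** *Let $\ell=\lceil C\log^2L\rceil$. There are operators $0\le k_x\le1$, supported in the ball $B_x$ of radius $\ell$ about $x$, such that $\tilde H=\sum_xk_x$ is $\gamma/3$-gapped, with negligible ground energy and ground state $\tilde\Omega\approx\Omega$.*

*Proof.* Average the time evolution of $h_x-\langle h_x\rangle_\Omega$ against a centered Gaussian of variance $\log^2L$. The resulting operators sum to $H-E_0$. By the gap, each annihilates $\Omega$ up to a negligible error. By the Lieb–Robinson bound, they are negligibly close to Hermitian operators $a_x$ supported in $B_x$, with $\|a_x\|\le2$.

Put $k_x=|a_x|/2$. Then $k_x\Omega\approx0$ and $2\tilde H\ge\sum_xa_x\approx H-E_0$. The min-max principle gives the claim. ∎

**Lemma 2** (compare [16, 19]). *Let $A\subset\Lambda$ have at most $n$ boundary edges. In either $\Omega$ or $\tilde\Omega$, the variance of $-\log\rho_A$ is $\lesssim n$.*

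*Proof.* Write the ground state in Schmidt form $\sum_j\sqrt{\lambda_j}|jj\rangle$. For a term $h$ of the corresponding Hamiltonian, let
$$f_h(z)=\sum_{j,j'}\lambda_j^{1/2-z}\lambda_{j'}^{1/2+z}\langle jj|h|j'j'\rangle .$$
This is constant unless $h$ crosses the cut. We have $|f_h|\le1$ on $\operatorname{Re}z=0$. On $\operatorname{Re}z=\pm\frac12$ we have $|f_h|\le\|h\|_\pi\le e^{C\ell^2}$, because the row and column sums of $|A_{jj'}B_{jj'}|$ are at most $\|A\|\|B\|$. The three-lines theorem and Cauchy's estimate give $|f_h''(0)|\le C\ell^4$.

Put $\xi=\sum_j\sqrt{\lambda_j}\log\lambda_j\,|jj\rangle$. Then $\sum_hf_h''(0)=-2\langle\xi,(H-E_0)\xi\rangle$, and likewise for $\tilde H$. This expectation is at least the gap times the variance. Only $C\ell^2n$ terms cross the cut. ∎

## 3. A cost function and a Jensen inequality

A *layering* of a finite quantum system is an ordered partition
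$$\mathbf Y=(Z_0,Y_1,Z_1,\dots,Y_K,Z_K).$$
The $Y_g$ are its *bands*. Let $P_g$ and $F_g$ be the unions of the layers before and after $Y_g$. Put
$$I_g(\psi)=I(P_g:F_g)_\psi=S(P_g)_\psi+S(P_gY_g)_\psi-S(Y_g)_\psi .$$
For $\mathcal G\subset\{1,\dots,K\}$, let $\mathbf Y_{\mathcal G}$ be obtained by merging every band outside $\mathcal G$ with its neighbours.

Consider representations
$$\psi=(V_1\otimes\dots\otimes V_K)(\alpha_0\otimes\dots\otimes\alpha_K),\tag{1}$$
with vectors $\alpha_g\in b_g\otimes\mathcal H_{Z_g}\otimes a_{g+1}$ and linear maps $V_g:a_g\otimes b_g\to\mathcal H_{Y_g}$. Here $a_g,b_g$ are arbitrary finite-dimensional Hilbert spaces, and $b_0=a_{K+1}=\mathbb C$. Define the *cost*
$$N_{\mathbf Y}(\psi)=\inf\prod_g\|V_g\|\prod_g\|\alpha_g\|.$$
With no bands, this is $\|\psi\|$.

**Lemma 3.**

(a) *$N_{\mathbf Y}$ is continuous, and $N_{\mathbf Y}(\psi)\ge\|\psi\|$.*

(b) *If $T$ acts on one layer, then $N_{\mathbf Y}(T\psi)\le\|T\|N_{\mathbf Y}(\psi)$. If $T$ acts on two adjacent layers, the same holds with $\|T\|_\pi$.*

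(c) *Moving sites from $Z_{g-1}$ or $Z_g$ into $Y_g$ does not increase the cost.*

*Proof.* (a) The lower bound is clear. Given two representations, rescale each so that its $2K+1$ factors have equal norms. Taking direct sums of the auxiliary spaces shows that $N^{2/(2K+1)}$ is subadditive for $K\ge1$. Since $N$ is homogeneous and finite on product vectors, it is continuous.

(b) In the first case, absorb $T$ into one factor. In the second, write $T=\sum_jA_j\otimes B_j$ with $\|A_j\|=\|B_j\|$. Replace the two adjacent factors $\alpha,V$ by $\sum_jA_j\alpha\otimes|j\rangle$ and $\sum_jB_jV\otimes\langle j|$. Each norm grows by a factor at most $(\sum_j\|A_j\|^2)^{1/2}$.

(c) Include the moved sites in $a_g$ or $b_g$, and let $V_g$ act on them as the identity. ∎

A *disc* is a vector-valued function that is continuous on $|z|\le1$ and holomorphic inside. Integrals over the unit circle use normalized measure.

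**Lemma 4.** *Given $\mathbf Y$ and weights $\theta_g\in[0,1]$, there is a Borel function $\Psi$ with the following properties.*

(a) *$\Psi(\psi)\ge\log\|\psi\|+\frac12\sum_g\theta_gI_g(\psi)$ for $\psi\ne0$.*

(b) *$\Psi(f(0))\le\int\Psi(f(z))$ for every disc $f$.*

(c) *Let $\Gamma_g$ be arcs of measure $\theta_g$, and let $\mathcal G(z)=\{g:z\in\Gamma_g\}$. For every disc $f$,*
$$\Psi(f(0))\le\int\log N_{\mathbf Y_{\mathcal G(z)}}(f(z)).$$

*Proof.* Take $p$ copies of the system. The symmetric group permutes the copies of any subsystem $A$. Let $D_A$ act on each isotypic component as the dimension of the corresponding irreducible representation. It is the image of a fixed central element of the group algebra. We use four facts.

1. $D_A$ and $D_B$ commute if $A,B$ are nested or disjoint.
2. $D_A\xi^{\otimes p}=D_B\xi^{\otimes p}$ for $\xi\in\mathcal H_A\otimes\mathcal H_B$. Indeed, a permutation on $A$ acts on this vector as its inverse does on $B$, and every permutation is conjugate to its inverse.
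3. A permutation-invariant $\sigma\ge0$ commutes with $D_A$ and satisfies $\sigma D_A\le\operatorname{Tr}\sigma$. This follows by counting the multiplicities of its eigenvalues.
4. $1\le D_A\le(\dim\mathcal H_A)^p$, and $\operatorname{Tr}D_A^{-1}$ is bounded by a polynomial in $p$, by Schur–Weyl duality.

In a state $\rho^{\otimes p}$, fact 3 and positivity of relative entropy give
$$pS(\rho)-\log\operatorname{Tr}D_A^{-1}\le\langle\log D_A\rangle\le pS(\rho).\tag{2}$$

The positive operators $M_g=D_{P_g}D_{P_gY_g}D_{Y_g}^{-1}$ commute with one another. Define
$$\Psi(\psi)=\limsup_{p\to\infty}\frac1p\log\Big\|\prod_gM_g^{\theta_g/2}\psi^{\otimes p}\Big\|.$$
Jensen's inequality and (2) give (a). The logarithm of the norm of a holomorphic function is subharmonic. This gives (b), by the reverse Fatou lemma and the bounds in fact 4.

For (c), we first show that
$$\limsup_{p\to\infty}\frac1p\log\Big\|\prod_{g\in\mathcal G}M_g^{1/2}\psi^{\otimes p}\Big\|\le\log N_{\mathbf Y_{\mathcal G}}(\psi).\tag{3}$$
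Merging does not change the remaining $M_g$, so we may assume that $\mathcal G$ contains every band. Take a representation (1) with unit vectors $\alpha_g$.

The maps $V_g^{\otimes p}$ intertwine the permutation actions. We may therefore remove them, at the price of a factor $\prod_g\|V_g\|^p$, and replace $Y_g$ by $a_gb_g$. By facts 1 and 2, the remaining squared norm is the expectation of
$$\bigotimes_g D_{a_g}D_{b_g}D_{a_gb_g}^{-1}$$
in $\bigotimes_g\alpha_g^{\otimes p}$.

Take the partial expectation in $\alpha_0^{\otimes p}$, and let $\rho$ be the marginal of $\alpha_0$ on $a_1$. The first tensor factor becomes a positive operator on the copies of $b_1$. Two applications of fact 3 bound it:
$$D_{b_1}\operatorname{Tr}_{a_1}\!\big(\rho^{\otimes p}D_{a_1}D_{a_1b_1}^{-1}\big)\le D_{b_1}\operatorname{Tr}_{a_1}D_{a_1b_1}^{-1}\le\operatorname{Tr}D_{a_1b_1}^{-1}.$$
The last quantity is polynomially bounded in $p$. Repeating with $\alpha_1,\alpha_2,\dots$ proves (3).

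Now let $\chi_g$ be the holomorphic function whose real part is the harmonic measure of $\Gamma_g$, with $\chi_g(0)=\theta_g$. The function $\prod_gM_g^{\chi_g(z)/2}f(z)^{\otimes p}$ is bounded and holomorphic. Its norm involves only the real parts of the $\chi_g$, whose boundary values are the indicators of the arcs. Subharmonicity, the reverse Fatou lemma and (3) give (c). ∎

## 4. A trial vector

In this section $(H,\Omega)$ may also be $(\tilde H,\tilde\Omega)$. Let $\mathbf Y$ be a layering of $\Lambda$, let $X\subset Z_0$, and write $S=S(X)$. Suppose $X$ and all $P_g,Y_g,F_g$ have at most $Cn$ boundary edges. Fix $0<\epsilon\le1/10$.

Let $\Pi_A$ project onto the eigenvalues of $\rho_A$ in $[e^{-S(A)-\tau},e^{-S(A)+\tau}]$. By Lemma 2 and Chebyshev's inequality, we can choose
$$\log^2L\le\tau\lesssim K\sqrt n/\epsilon$$
so that $\|(1-\Pi_A)\Omega\|\le\epsilon/(3K)$ for each of the sets $X$, $Y_g$, $P_g\setminus X$ and $P_gY_g\setminus X$. Put
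$$t=\frac{3(S+2\tau)}{\gamma},\qquad \beta_g=\tfrac12I_g(\Omega)+S-I(X:F_g)+2\tau .$$

Adjoin two copies $X',X''$ of $X$, on which $H$ does not act. In every layering, $X'$ joins the first layer and $X''$ joins the last.

**Lemma 5.** *There is a vector $\phi$ on $X'\Lambda X''$ such that, for every $\mathcal G$,*
$$\log N_{\mathbf Y_{\mathcal G}}(\phi)\le\sum_{g\in\mathcal G}\beta_g.\tag{4}$$
*Moreover, $\psi=e^{-t(H-E_0)}\phi$ satisfies $\log\|\psi\|\ge-S-2\tau$ and, for all disjoint $P,F\subset\Lambda$,*
$$I(X'P:FX'')_\psi\ge I(P:F)+2S-C(\epsilon S+\tau).\tag{5}$$

*Proof.* Let $\Omega^*$ be $\Omega$ with $X$ relabelled as $X''$, so that this factor now lies in the last layer. Write $\Omega^*$ in canonical matrix product form along the layers:
$$\Omega^*=\Theta_0\,\Sigma_1^{-1}\,\Theta_1\,\Sigma_2^{-1}\cdots\Sigma_{2K}^{-1}\,\Theta_{2K}.$$
Here $\Sigma_j$ is the diagonal matrix of nonzero Schmidt coefficients at the $j$th cut. The tensor $\Theta_j$ is $\Omega^*$ itself, written in the Schmidt bases of the systems before and after layer $j$.

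Insert the typical projection $\Pi$ on every bond and apply $\Pi_{Y_g}$ to every band. Call the result $\Omega^\flat$. This is the same as applying the nested projections to $\Omega^*$ from the largest initial region to the smallest, followed by the band projections. Hence $\|\Omega^\flat-\Omega^*\|\le\epsilon$.

For the same reason, any block of consecutive tensors, with its inner bonds contracted, has Hilbert-space norm at most $1$. We use these blocks as the vectors $\alpha$ for $\mathbf Y_{\mathcal G}$.

A projected band tensor, viewed as a map from its two bonds to $Y_g$, has operator norm at most $e^{(\tau-S(Y_g))/2}$. Absorb its two projected bond matrices into it. This gives a map $V_g$ with
$$\log\|V_g\|\le\tfrac12I(P_g\setminus X:F_gX)+\tfrac32\tau .$$
By purity of $\Omega$,
$$I(P_g\setminus X:F_gX)=I_g(\Omega)+2S-I(X:F_g)-I(X:Y_gF_g).$$
Since $I(X:Y_gF_g)\ge I(X:F_g)$, we get $\log\|V_g\|\le\beta_g$.

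Write $\Omega=\sum_j\sqrt{\lambda_j}|j\rangle_X|j\rangle_{X^c}$, and let $\sum'$ run over the indices selected by $\Pi_X$. Define
$$\phi=\Big(e^{-S-\tau}{\sum}'\lambda_j^{-1/2}|j\rangle_{X'}|j\rangle_X\Big)\otimes\Omega^\flat .$$
The first factor lies in the first layer and has norm at most $1$. This proves (4).

The component of $\phi$ in the ground space is $e^{-S-\tau}\,\Omega\otimes W\Omega^\flat$, where $W=\sum'|j\rangle_{X'}\langle j|_{X^c}$. The vector $W\Omega^\flat$ is within $\epsilon$ of $W\Omega^*=\sum'\sqrt{\lambda_j}|jj\rangle$. The latter has norm at least $1-\epsilon$ and entanglement entropy at least $S-\tau-1$. Both marginals on $X'$ lie in a common space of dimension at most $e^{S+\tau}$. By Fannes's inequality, $W\Omega^\flat$ has entanglement entropy at least $S-C(\epsilon S+\tau)$.

Finally, the gap gives $\|e^{S+\tau}\psi-\Omega\otimes W\Omega^\flat\|\le e^{-\tau}$, which is negligible. The remaining claims follow. ∎

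We use the lemma as follows. Let $\mathbf Y^+$ be another layering with $K$ bands, with mutual informations $I_g^+$. Suppose we have shown
$$\log\|\psi\|+\tfrac12\sum_g\theta_gI_g^+(\psi)\le\sum_g\theta_g\beta_g+\mathcal E.\tag{6}$$
Then Lemma 5 gives
$$\sum_g\theta_gI(X:F_g)\le S+2\tau+\mathcal E+\sum_g\theta_g\Big[\tfrac12\big(I_g(\Omega)-I_g^+(\Omega)\big)+C(\epsilon S+\tau)\Big].\tag{7}$$
The long-range information on the left is counted once per band, whereas the leading $S$ on the right is paid only once.

## 5. Entropy below the volume

Let $\mathsf A(e)$ be the statement that every $a\times b$ rectangle with $a\le b$, in either orientation, has entropy $\lesssim a^eb$.

For $e\ge0$, it suffices to prove the bound $\lesssim r^{1+e}$ for squares whose side $r\le cL$ is a power of a fixed integer. Indeed, a greedy tiling of the rectangle uses $O(b/r)$ such squares of each side $r\le a$, and entropy is subadditive.

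**Proposition 6.** *$\mathsf A(e_0)$ holds for some $e_0\in(\frac12,1)$.*

*Proof.* Let $A$ be a large integer, and put $A'=1+8R(A+1)$. Let $X$ be a square of side $r\le L/A'$, and let $d=\operatorname{dist}(\cdot,X)$. For $1\le g\le K=Ar$, set
$$Y_g=\{4R(r+g)-2R<d\le4R(r+g)\},\qquad\theta_g=\frac{3}{(r+g)\Sigma},$$
where $\Sigma=\sum_g(r+g)^{-1}\ge\log(A/2)$. Each term of $H$ meets at most two layers, and these are adjacent.

Center the arcs $\Gamma_g$ at $z=1$, and take
$$f(z)=e^{-t(1-z)(H-E_0)}\phi .$$
The number of terms that meet two layers of $\mathbf Y_{\mathcal G(z)}$ is $n(z)\le C\sum_{g\in\mathcal G(z)}(r+g)$. Removing them from $H-E_0$ leaves a sum of single-layer operators that is bounded below by $-n(z)$. Since $\operatorname{Re}(1-z)\ge0$, the Trotter formula and Lemma 3 give
$$\log N_{\mathbf Y_{\mathcal G(z)}}(f(z))\le\log N_{\mathbf Y_{\mathcal G(z)}}(\phi)+Ct|1-z|\,n(z).$$

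On $\Gamma_g$ we have $|1-z|\le\pi\theta_g$. Thus Lemma 4 and (4) yield (6), with $\mathbf Y^+=\mathbf Y$ and
$$\mathcal E\le Ct\sum_g(r+g)\theta_g^2\le C(S+\tau)/\Sigma .$$
Here $C$ does not depend on $A$. Since $\sum_g\theta_g=3$, inequality (7) gives
$$3I(X:F_K)\le S+C(\epsilon+1/\Sigma)S+C\tau .$$
Fix $\epsilon$ small and $A$ large. Then $I(X:F_K)\le S(X)+C\tau$, with $\tau\lesssim r^{3/2}$.

The complement of $F_K$ is a square $X\cup U$ of side $A'r$, where $U$ consists of $A'^2-1$ squares of side $r$. By purity, the last inequality says $S(XU)\le S(U)+C\tau$. Hence the largest entropy $s(r)$ of a square of side $r$ satisfies
$$s(A'r)\le(A'^2-1)\,s(r)+C(\log L)^Cr^{3/2}.$$
Iteration proves the claim, with $e_0$ defined by $A'^{\,1+e_0}=A'^2-1$. ∎

## 6. A power saving for mutual information

Put $\delta=(1-e_0)/12$. Assume $\mathsf A(e)$ for some $0\le e\le e_0$. Let $X$ be a rectangle with both sides at most $n\le\kappa L$. Put $d=\operatorname{dist}(\cdot,X)$ and $F=\{d>n^{1-\delta}\}$. In this section we prove
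$$I(X:F)\lesssim n^{1+e-\delta}.\tag{8}$$

We work with $(\tilde H,\tilde\Omega)$, which changes all entropies negligibly. Set
$$K=\lceil n^\delta\rceil,\qquad m=\lfloor n^{1-\delta}/(10K^2)\rfloor,\qquad\epsilon=1/K .$$
The bound (8) is trivial if $n$ is at most a fixed power of $\log L$. We may therefore assume $K\ge10$ and $m\ge\ell^2$.

### 6.1 Choice of bands

Let $c_g=(10g-5)Km$ for $1\le g\le K$. The mutual information across the band $\{|d-c_g|\le r\}$ is nonincreasing in $r$. By $\mathsf A(e)$ it is $\lesssim n^{1+e}$. By the pigeonhole principle, there is $r_g\in\{2m,4m,\dots,2Km\}$ such that the bands
$$Y_g=\{|d-c_g|\le r_g\},\qquad Y_g^+=\{|d-c_g|\le r_g+2m\}$$
satisfy
$$I_g(\tilde\Omega)-I_g^+(\tilde\Omega)\lesssim n^{1+e}/K.\tag{9}$$
The sets $Y_g^+$ lie between $X$ and $F$, and are at distance at least $2Km$ from one another. Apply Lemma 5 to $\mathbf Y$. We have
$$\tau\lesssim K^2\sqrt n\lesssim n^{1-\delta},\qquad S,\,t\lesssim n^{1+e}.\tag{10}$$

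Any set $Y$ with $\bigcup_gY_g\subset Y\subset\bigcup_gY_g^+$ defines a layering with layers $Y\cap Y_g^+$ and $Z_g\setminus Y$. Write $N_Y$ for its cost. We say that $Y$ *cuts* $B_x$ if $B_x$ meets both $Y$ and its complement. Since $\ell\ll m$, an uncut ball lies in one layer, and a cut ball lies in two adjacent layers.

### 6.2 A smoothed cost

Choose $\theta=1/(C\ell^2)$ so that $e^{-1/\theta}\|k_x\|_\pi\le e^{-\ell^2}$ for every $x$ and every bipartition. Fix an arc $\Gamma$ of measure $\theta$. For $\xi\ne0$, define
$$\mathcal N_Y(\xi)=\inf\Big\{\int_\Gamma\log N_Y(f)+\int_{\Gamma^c}\log\|f\|\ :\ f\text{ a disc},\ f(0)=\xi\Big\}.$$
Adding constant vectors to $f$ shows that $\mathcal N_Y$ is upper semicontinuous.

Let $\Psi^+$ be the function of Lemma 4 for $\mathbf Y^+$, with all weights equal to $\theta$. Lemmas 3 and 4, together with (4) applied to the constant disc, give
$$\Psi^+\le\mathcal N_Y,\qquad\mathcal N_Y(\phi)\le\theta\sum_g\beta_g.\tag{11}$$
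Also, $\mathcal N_Y$ does not increase when $Y$ is enlarged, or when a contraction supported in an uncut ball is applied.

For a cut ball, the first-order increase can be cancelled by enlarging $Y$ with a small probability.

**Lemma 7.** *Let $Y\subset Y'$ be two sets as above, and suppose $Y'$ does not cut $B_x$. Let $\operatorname{Re}\zeta\ge0$ and $0<p<1$. Then*
$$(1-p)\,\mathcal N_Y(e^{-\zeta k_x}\xi)+p\,\mathcal N_{Y'}(e^{-\zeta k_x}\xi)\le\mathcal N_Y(\xi)+C\frac{|\zeta|^2}{p}+2e^{-\ell^2}|\zeta| .$$
*In addition, $\mathcal N_Y(e^{-\zeta k_x}\xi)\le\mathcal N_Y(\xi)+C|\zeta|$.*

*Proof.* Choose a smooth real function on the circle that has mean zero, equals $-1/\theta$ on $\Gamma$, and is at most $2$. Let $a(z)$ be the outer function with this log-modulus and $a(0)=1$. Thus $|a|\le e^2$, and $|a|=e^{-1/\theta}$ on $\Gamma$.

Let $f$ be a disc with $f(0)=\xi$, and let $v(f)$ be its value in the definition of $\mathcal N_Y$. For any $\lambda\in\mathbb C$, use the disc $e^{-\lambda a(z)k_x}f(z)$. On $\Gamma$, Lemma 3(b) shows that the integrand grows by at most $e^{-\ell^2}|\lambda|$. Off $\Gamma$, Hoeffding's lemma for $0\le k_x\le1$ gives
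$$\log\|e^{-\lambda ak_x}f\|\le\log\|f\|-\operatorname{Re}(\lambda a)\langle k_x\rangle_f+C|\lambda|^2,$$
where $\langle\cdot\rangle_f$ is the normalized expectation. With $\mu=\int_{\Gamma^c}a\,\langle k_x\rangle_f$, we obtain
$$\mathcal N_Y(e^{-\lambda k_x}\xi)\le v(f)-\operatorname{Re}(\lambda\mu)+C|\lambda|^2+e^{-\ell^2}|\lambda|.\tag{12}$$

Put $\zeta'=-(1-p)\zeta/p$. Then $e^{-\zeta k_x}=e^{-\zeta k_x/p}e^{-\zeta'k_x}$, and $e^{-\zeta k_x/p}$ is a contraction. Therefore
$$\mathcal N_{Y'}(e^{-\zeta k_x}\xi)\le\mathcal N_{Y'}(e^{-\zeta'k_x}\xi)\le\mathcal N_Y(e^{-\zeta'k_x}\xi).$$
Average (12) for $\lambda=\zeta$ and $\lambda=\zeta'$, with weights $1-p$ and $p$. The terms containing $\mu$ cancel. Taking the infimum over $f$ gives the first claim. The second follows from the same disc and $\|e^{-\zeta ak_x}\|\le e^{C|\zeta|}$. ∎

### 6.3 Evolution with growing bands

Let $\eta_0(x)=\min_g(|d(x)-c_g|-r_g)$. This function is $1$-Lipschitz, and
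$$\{\eta_0\le0\}=\bigcup_gY_g,\qquad\{\eta_0\le2m\}=\bigcup_gY_g^+ .$$
We evolve a pair $(f,\eta)$. Here $f$ is a nowhere vanishing disc, and $\eta$ is a $2$-Lipschitz function on $\Lambda$ with $0\le\eta_0-\eta\le m$. For $z=e^{2\pi is/m}$ with $0\le s<m$, put
$$Y(z)=\{\eta\le s\},\qquad\mathcal V=\int\mathcal N_{Y(z)}(f(z)).$$
Start from $f\equiv\phi$ and $\eta=\eta_0$. By (11), initially $\mathcal V\le\theta\sum_g\beta_g$.

Let $j$ be a large integer. Put $\Delta=t/j$ and $v=m/(4C_1\ell^3t)$, with $C_1$ fixed below. Sweep $j$ times through $\Lambda$ in a fixed order. At the site $x$, let $s_x=\min_{B_x}\eta$ and do the following.

1. Replace $f(z)$ by $e^{-\zeta(z)k_x}f(z)$, where $\zeta(z)=\Delta(1-ze^{-2\pi is_x/m})$.
2. With probability $v\Delta$, independently of the past, replace $\eta$ by $\min\{\eta,\ s_x+2\operatorname{dist}(\cdot,B_x)\}$.

If $\max(\eta_0-\eta)>m-4\ell$, we call the process *frozen* and omit step 2. An update in step 2 preserves the Lipschitz bound and enlarges every $Y(z)$. It also makes $\eta$ constant on $B_x$, so afterwards no $Y(z)$ cuts $B_x$.

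*Freezing has negligible probability.* Write $D=\eta_0-\eta$. By the Lipschitz bounds, an update at $x$ gives
$$D_{\rm new}(y)\le\max\{D(y),\ D(x)+4\ell-\operatorname{dist}(x,y)\}.$$
In particular, $D\le m$ always holds. The update increases $\mathcal Z=\sum_ye^{D(y)/\ell}$ by at most $C_1\ell^2e^{D(x)/\ell}$, for an absolute constant $C_1$. Since $D$ never decreases, over one sweep we have
$$\mathbb E\mathcal Z_{\rm end}\le\mathbb E\mathcal Z_{\rm start}+C_1\ell^2v\Delta\,\mathbb E\mathcal Z_{\rm end}.$$
For large $j$, the final expectation is therefore at most $|\Lambda|e^{2C_1\ell^2vt}=|\Lambda|e^{m/(2\ell)}$. By Markov's inequality, the probability of freezing is at most $|\Lambda|e^{4-m/(2\ell)}$. This is negligible because $m\ge\ell^2$.

*The increase of $\mathcal V$.* We have $\operatorname{Re}\zeta(z)\ge0$. Hence the integrand does not increase at points $z$ where $B_x$ is uncut.

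If $Y(z)$ cuts $B_x$, then $s_x\le s<s_x+4\ell$. These $z$ have measure at most $4\ell/m$, and they satisfy $|\zeta(z)|\le C\Delta\ell/m$. Apply Lemma 7 with $p=v\Delta$. The expected increase in an unfrozen step is at most
$$C\Delta\Big(\frac{\ell^3}{m^3v}+e^{-\ell^2}\Big).$$
A frozen step increases $\mathcal V$ by at most $C\Delta$. All frozen steps together thus contribute at most $Ct|\Lambda|$ times the probability of freezing, which is negligible.

At most $Cn^2$ balls can ever be cut. By (10) and the choice of $\delta$, the total expected increase is bounded, uniformly in large $j$, by
$$\mathcal E\lesssim\frac{t^2n^2}{m^4}+1\lesssim n^{1+e}\,n^{e-1+12\delta}+1\lesssim n^{1+e}.$$

*Conclusion.* By Lemma 4(b) and (11), we always have $\Psi^+(f(0))\le\mathcal V$. Since $\zeta(0)=\Delta$, the final vector $f(0)$ is deterministic. By the Trotter formula, it converges to $e^{-t\tilde H}\phi$ as $j\to\infty$. This limit is the vector $\psi$ of Lemma 5 times a scalar $\approx1$.

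Take expectations, use Lemma 4(a), and let $j\to\infty$. We obtain (6) with $\mathcal E\lesssim n^{1+e}$. Now (7), (9) and (10) give
$$\theta K\,I(X:F)\lesssim n^{1+e}+\theta K\big(n^{1+e}/K+n^{1-\delta}\big).$$
Since $1/\theta\lesssim1$, this proves (8). ∎

## 7. Proof of Theorem C

**Improving the exponent.** Assume $\mathsf A(e)$ with $0\le e\le e_0$. Let $X$ be a square of side $n\le L/3$, let $F$ be as in (8), and let $U$ be the collar between them. The collar consists of four rectangles of width at most $n^{1-\delta}$ and length at most $3n$. By purity and (8),
$$2S(X)=I(X:U)+I(X:F)\le2S(U)+I(X:F)\lesssim n^{1+(1-\delta)e}.$$
Thus $\mathsf A(e)$ implies $\mathsf A((1-\delta)e)$. Starting from Proposition 6, a bounded number of steps gives $\mathsf A(\delta/2)$.

Put $\delta'=\delta/3$, and let $X,F,w$ be as in the theorem. With $d=\operatorname{dist}(\cdot,X)$, set $X_1=\{d\le w/3\}$ and $F_1=\{d>2w/3\}$. Applying (8) with $n=\kappa L$ gives
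$$I:=I(X_1:F_1)\lesssim L^{1-\delta/2},\qquad\text{so}\quad I=o(w).$$

**An overlap bound.** Take two copies of the system, with Hamiltonian $H_2=H\otimes1+1\otimes H$ and ground state $\Omega_2=\Omega\otimes\Omega$. Let $U_1$ swap the copies of $X_1$, and write $\rho=\rho_{X_1F_1}$. By Uhlmann's theorem, there is a unitary $V$ on the copies of $\Lambda\setminus(X_1\cup F_1)$ such that
$$b:=\langle\Omega_2,VU_1\Omega_2\rangle=\big\|\sqrt\rho^{\,\otimes2}U_1\sqrt\rho^{\,\otimes2}\big\|_1\ge\operatorname{Tr}\big(\sqrt\rho^{\,\otimes2}U_1\sqrt\rho^{\,\otimes2}U_1\big).$$
The last trace is the sum of the fourth powers of the operator Schmidt coefficients of $\sqrt\rho$. The largest coefficient is at least $\operatorname{Tr}(\sqrt\rho\sqrt{\rho_{X_1}\otimes\rho_{F_1}})$, which is at least $e^{-I/2}$ by Jensen's inequality. Hence $b\ge e^{-2I}$.

**Filtering.** Let $O$ be the average of $e^{isH_2}VU_1e^{-isH_2}$ against a centered Gaussian of variance $w$. By the gap, both $O\Omega_2$ and $O^*\Omega_2$ are within $e^{-cw}$ of $b\Omega_2$.

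The unitary $e^{isH_2}U_1e^{-isH_2}U_1$ is the time-ordered exponential generated by the evolution of $H_2-U_1H_2U_1$. This difference is supported within distance $2R$ of the boundary of $X_1$. Discard the times $|s|>cw$, and apply the Lieb–Robinson bound to this generator and to $V$. We get
$$\|O-WU_X\|\le e^{-cw},$$
where $U_X$ swaps the copies of $X$, and $W$ is supported on the copies of $\Lambda\setminus(X\cup F)$.

Let $A$ act on the copies of $XF$, with $\|A\|\le1$. The operator $W$ commutes with $A$ and with $U_X$. Up to errors $Ce^{-cw}$, the expectations in $\Omega_2$ therefore satisfy
$$b\langle U_XA\rangle=\langle OU_XA\rangle=\langle WA\rangle=\langle AW\rangle=\langle AU_XO\rangle=b\langle AU_X\rangle .$$
It follows that
$$\|U_X\rho_{XF}^{\otimes2}U_X-\rho_{XF}^{\otimes2}\|_1\le Ce^{2I-cw}.$$
Tracing out the second copy turns these two states into $\rho_X\otimes\rho_F$ and $\rho_{XF}$. Since $I=o(w)$, the theorem follows. ∎

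## 8. Inserting a column

Assume now that $H$ commutes with $T_1$. An *interval* is a union of consecutive columns $\{x_1\}\times\mathbb Z_{L_2}$. Let $\rho_j$ be the marginal of $\Omega$ on an interval of $j$ columns.

Put $\Lambda'=\mathbb Z_{L_1+1}\times\mathbb Z_{L_2}$. A state on $\Lambda'$ *matches up to length $J$* if its marginal on every interval of $j\le J$ columns is $\approx\rho_j$.

**Proposition 8.** *There is a pure state $\Omega'$ on $\Lambda'$ that matches up to length $0.9L_1$. Every state on $\Lambda'$ that matches up to length $0.6L_1$ is $\approx|\Omega'\rangle\langle\Omega'|$.*

*Proof.* Let $w=\lfloor L_1/100\rfloor$. By Theorem C, two intervals of $\Lambda$ separated on both sides by at least $w$ columns are in a product state, up to a negligible error.

*Existence.* We glue with a recovery channel, as in the entanglement bootstrap [20]. Divide $\Lambda$ into consecutive intervals $B_1,X,B_2,E$ of lengths $w,\ L_1-4w,\ w,\ 2w$. Since $\rho_{XE}\approx\rho_X\otimes\rho_E$, Uhlmann's theorem gives an isometry $V:B_1B_2\to B'B''$ with
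$$V\Omega\approx\alpha_{XB'}\otimes\beta_{EB''}.$$
Define a channel $\mathcal R:B_1B_2\to B_1B_2E$ as follows: apply $V$, discard $B''$, prepare $\beta$, and apply a channel that inverts $V$ on its range. Then $\mathcal R(\rho_{B_1XB_2})\approx|\Omega\rangle\langle\Omega|$.

Let $\hat X$ have one more column than $X$. Regard $\rho_{L_1-2w+1}$ as a state on $B_1\hat XB_2$, and put
$$\sigma=\mathcal R(\rho_{L_1-2w+1}).$$
This is a state on $B_1\hat XB_2E=\Lambda'$.

Let $\hat M\subset\hat X$ be an interval of $w+1$ columns. Let $M\subset X$ be the interval of $w$ columns that leaves the same number of columns on each side. Tracing $\hat M$ out of $\rho_{L_1-2w+1}$, and tracing $M$ out of $\rho_{B_1XB_2}$, give the same product of two interval states, up to a negligible error. These partial traces commute with $\mathcal R$. Hence
$$\operatorname{Tr}_{\hat M}\sigma\approx\operatorname{Tr}_M|\Omega\rangle\langle\Omega|=\rho_{L_1-w}.$$
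Every interval of $\Lambda'$ with at most $0.9L_1$ columns misses some such $\hat M$. So $\sigma$ matches up to length $0.9L_1$.

*Purity and uniqueness.* The function $s(j)=S(\rho_j)$ is concave by strong subadditivity, and $s(j)=s(L_1-j)$. Hence $s(j)\ge s(w)$ for $w\le j\le L_1-w$.

Let $w\le j\le L_1-3w$. Divide $\Lambda$ into an interval of length $j$, two adjacent buffers of length $w$, and the remaining interval. Factorization and purity give
$$s(j)+s(L_1-j-2w)\approx S(\text{buffers})\le2s(w).$$
Therefore $s(j)\approx s(w)$ throughout this range.

Now let $\sigma'$ match up to length $0.6L_1$. Cover $\Lambda'$ by two intervals $A_1,A_2$ of nearly equal length that overlap in two intervals of length $w$. The marginal on the overlap is determined by the marginal on $A_1$, so it is $\approx\rho_w\otimes\rho_w$. Strong subadditivity gives
$$S(\sigma')\le S(A_1)_{\sigma'}+S(A_2)_{\sigma'}-S(A_1\cap A_2)_{\sigma'}\approx s(w)+s(w)-2s(w)=0 .$$
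Thus every such $\sigma'$ is negligibly close to a pure state. Applied to $\sigma$, this gives $\Omega'$. Applied to $(\sigma+\sigma')/2$, it gives $\sigma'\approx\sigma$. ∎

## 9. Proof of Theorem A

The ground state is unique, so each $\rho_j$ is invariant under the symmetry. Let $U_g=u_g^{\otimes\Lambda'}$. Then $U_g\Omega'$ matches with the same errors as $\Omega'$. By Proposition 8,
$$U_g|\Omega'\rangle\langle\Omega'|U_g^{-1}\approx|\Omega'\rangle\langle\Omega'|,$$
uniformly in $g$.

The closed convex hull of these states has a unique element of least Hilbert–Schmidt norm. That element is $G$-invariant. It is also close to $|\Omega'\rangle\langle\Omega'|$, so it has a simple eigenvalue greater than $1/2$. The corresponding eigenvector $\xi$ satisfies $U_g\xi=\lambda_g\xi$ with phases $\lambda_g$.

Applying $U_gU_{g'}=\omega(g,g')^{|\Lambda'|}U_{gg'}$ to $\xi$ shows that $\omega^{|\Lambda'|}$ is the coboundary of $\lambda$. Hence $(L_1+1)L_2[\omega]=0$. The invariant ray of $\Omega$ gives $L_1L_2[\omega]=0$ in the same way. Subtracting, $L_2[\omega]=0$. ∎

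## 10. Proof of Theorem B

We apply the flux argument of [4, 6] to both $\Omega$ and $\Omega'$. No gap is available on $\Lambda'$, and Proposition 8 takes its place.

**Local currents.** By averaging, we may assume that the $h_x$ are translates of one another and commute with the total charge. Then
$$i[H,Q_x]=\sum_yI_{xy},\qquad I_{xy}=i[h_y,Q_x]-i[h_x,Q_y]=-I_{yx}.$$
Let $\mu$ be the centered Gaussian measure of variance $\log^2L$. The $\mu$-average of the time evolution of $Q_x$ is
$$Q_x+\sum_y\int d\mu(s)\int_0^sI_{xy}(s')\,ds' .$$
By the gap, it maps $\Omega$ to a vector $\approx\nu\Omega$.

Restrict to $|s|\le\log^2L$, and evolve $I_{xy}$ only with the terms within distance $C\log^2L$ of $\{x,y\}$. Call the negative of the resulting double integral $j_{xy}$. These operators are Hermitian, antisymmetric in $x,y$, translation covariant and charge conserving. They have norm and diameter $\lesssim1$, and vanish if $\operatorname{dist}(x,y)>R$. They satisfy
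$$\Big(Q_x-\sum_yj_{xy}\Big)\Omega\approx\nu\Omega.\tag{13}$$
The same local operators are defined on $\Lambda'$. The squared error in (13) is a local expectation, so (13) also holds for $\Omega'$.

**Loop operators.** On either torus, let $Q_{[a,b)}$ be the charge in rows $a,\dots,b-1$. Let $J_a$ be the sum of $j_{xy}$ over pairs that straddle the line between rows $a-1$ and $a$, with $x$ below and $y$ above. Choose $r\lesssim1$ so that $J_a$ is supported in rows $[a-r,a+r)$, and define
$$\mathcal F_a=\exp\big(2\pi i(Q_{[a,a+r)}+J_a)\big).$$
Let $L_2/3\le b-a\le L_2/2$. Charges are integers and $J_b$ commutes with $Q_{[b-r,b+r)}$, so
$$\exp\big(2\pi i(Q_{[a,b)}+J_a-J_b)\big)=\mathcal F_a\mathcal F_b^{-1}.$$
Sum (13) over the rows $[a,b)$ and exponentiate. With primes denoting operators on $\Lambda'$, we get
$$\mathcal F_a\mathcal F_b^{-1}\Omega\approx e^{2\pi i\nu L_1(b-a)}\Omega,\qquad\mathcal F'_a\mathcal F_b'^{-1}\Omega'\approx e^{2\pi i\nu(L_1+1)(b-a)}\Omega'.\tag{14}$$

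**The original torus.** By Theorem C, the expectation of $\mathcal F_a\mathcal F_b^{-1}$ in $\Omega$ factorizes up to a negligible error. With (14), this gives $|\langle\mathcal F_a\rangle_\Omega|\approx1$. Thus $\mathcal F_a$ fixes $\Omega$ up to a phase and a negligible error. By $T_2$-invariance, the phase does not depend on $a$. Using (14) for two consecutive values of $b-a$, we obtain
$$e^{2\pi i\nu L_1}\approx1 .$$

**The enlarged torus.** The state $T_2\Omega'$ matches up to length $0.9L_1$. By Proposition 8, it agrees with $\Omega'$ up to a phase and a negligible error.

Next, let $A$ be an observable of norm at most $1$ on an interval of at most $0.6L_1$ columns. The generators of $\mathcal F_a$ and $\mathcal F'_a$ consist of the same local terms, of norm and diameter $\lesssim1$. By the Lieb–Robinson bound, $\mathcal F_a^{-1}A\mathcal F_a$ and $\mathcal F_a'^{-1}A\mathcal F'_a$ are negligibly close to one and the same observable on at most $0.9L_1$ columns. Therefore
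$$\langle A\rangle_{\mathcal F'_a\Omega'}\approx\langle A\rangle_{\mathcal F_a\Omega}\approx\langle A\rangle_\Omega .$$
So $\mathcal F_a'\Omega'$ matches up to length $0.6L_1$. By Proposition 8, $\mathcal F'_a$ fixes $\Omega'$ up to a phase and a negligible error. By the approximate $T_2$-invariance of $\Omega'$, these phases agree for all $a$ up to a negligible error. Now (14) gives
$$e^{2\pi i\nu(L_1+1)}\approx1 .$$

Dividing the two conclusions gives $e^{2\pi i\nu}\approx1$. Finally, $\Omega$ is an eigenvector of the total charge, so $\nu\in|\Lambda|^{-1}\mathbb Z$. For large $L$, this forces $\nu\in\mathbb Z$. ∎
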